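\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sHom}{\mathcal{H}\textit{om}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\reg}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
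\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[A cohomological Segre--Verlinde correspondence]{A cohomological Segre--Verlinde correspondence on Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Segre--Verlinde correspondence equates the Euler characteristic of a line bundle on the Hilbert scheme of points on a surface with the virtual length of a degeneracy locus. For surfaces with $p_g=q=0$ we show that it is induced by an isomorphism: restriction to the derived degeneracy locus is bijective on every cohomology group. No positivity or genericity is assumed, and the locus may have any dimension. We extend the result to tensor products of tautological objects and to moduli spaces of sheaves of higher rank. On every surface with $q=0$ we show that restriction is injective on global sections.
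\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective surface over $\C$ and let $X^{[n]}$ be its Hilbert scheme of $n$ points. A vector bundle $E$ on $X$ gives the \textit{tautological bundle} $E^{[n]}$, whose fibre over a subscheme $\xi$ is $\Ho^0(E_{|\xi})$. A line bundle $L$ on $X$ gives a line bundle $\DD_L$, obtained by descending $L^{\boxtimes n}$ to the symmetric product and pulling back to $X^{[n]}$. We set
\[\DD_L(r):=\DD_L\otimes(\det\reg_X^{[n]})^{\otimes r}\quad,\quad r\in\Z\,.\]
If the irregularity $q$ of $X$ is zero, every line bundle on $X^{[n]}$ has this form \cite{Fog}.

One would like to know the cohomology of these bundles and of their tensor products. For the twist $\DD_L$ this was studied by Danila \cite{Dan}, Scala \cite{Sca1} and Krug \cite{Kru1}. The last paper is our starting point. It describes the image of $E_1^{[n]}\otimes\dots\otimes E_k^{[n]}\otimes\DD_L$ under the Bridgeland--King--Reid--Haiman equivalence and finds the Euler characteristic when $n=2$ or $k=3$. Much less is known about the twists $\DD_L(r)$, although these are the line bundles which occur in Le Potier's strange duality. Their cohomology is known for $|r|\le1$ (see \cite{Kru2}), and there is a spectral sequence for $r=2$ and $n\le4$ \cite{Sca2}. For general $r$ most work concerns the \textit{Verlinde numbers} $\chi(\DD_L(r))$, see \cite{EGL}.

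The Verlinde numbers are related to the top Chern and Segre numbers of tautological bundles, which are the subject of Lehn's conjecture (\cite{Leh}, \cite{Voi}, \cite{MOP}). Let $p_g=q=0$ and let $V$ be a vector bundle on $X$ with
\begin{equation}\label{num}
\rk V=r+1\quad,\quad\det V=L\quad,\quad\chi(V)=(r-1)n+1\,.
\end{equation}
The \textit{Segre--Verlinde correspondence} says that
\begin{equation}\label{johnson}
\chi\bigl(X^{[n]},\DD_L(r)\bigr)=\int_{X^{[n]}}c_{2n}(V^{[n]})\,.
\end{equation}
Johnson \cite{Joh} conjectured this for del Pezzo surfaces and showed that it amounts to a relation between universal power series, which was made explicit in \cite{MOP}. G\"ottsche and Mellit \cite{GM} proved that relation by torus localisation and identities for Macdonald polynomials.

The right-hand side of (\ref{johnson}) is the virtual length of the degeneracy scheme
\[Q_V=\{\xi\in X^{[n]}\mid\Ho^0(V\otimes\I_\xi)\neq0\}\,.\]
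The conjecture came from the finite Quot scheme method. In good situations $Q_V$ is a finite reduced Quot scheme and its points give linearly independent sections of $\DD_L(r)$. This method was developed for Grassmannians, quivers and curves in \cite{Bel}, \cite{DSW}, \cite{MO}. It was carried out for general $V$ and sufficiently positive $L$ on certain rational surfaces in \cite{BGJ} and \cite{GL}. There, the fact that these sections span is deduced from (\ref{johnson}) and a vanishing theorem. In general $Q_V$ has components of positive dimension and $\DD_L(r)$ has higher cohomology, and then (\ref{johnson}) only compares two signed counts.

We prove that the correspondence holds for each cohomology group separately. Let $\reg^\vir_{Q_V}$ be the Eagon--Northcott complex of $Q_V$. It is the direct image of the structure sheaf of the derived scheme of pairs formed by a line of sections of $V$ and a subscheme on which they vanish. It equals $\reg_{Q_V}$ if $Q_V$ is finite.

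\begin{main}
Let $p_g=q=0$ and $n\ge1$. Let $V$ be any vector bundle on $X$ satisfying \textup{(\ref{num})} and $\Ho^2(V)=0$. Then the restriction map
\[\Ho^i\bigl(X^{[n]},\DD_L(r)\bigr)\longrightarrow\Ho^i\bigl(X^{[n]},\DD_L(r)\otimes\reg^\vir_{Q_V}\bigr)\]
is an isomorphism for every $i\in\Z$.
\end{main}

This covers rational and Enriques surfaces as well as all surfaces of general type with $p_g=0$. In theorem \ref{sv} we allow $V$ to be a complex, and then every line bundle on $X^{[n]}$ occurs. We also obtain the following results.
\begin{itemize}
\item The cohomology of $\DD_L(r)$ vanishes in degrees above $\dim Q_V$. The number of isolated points of $Q_V$ is at most $h^0(\DD_L(r))$, whatever the other components are (corollary \ref{conseq}).
\item There is a dual theorem for Segre classes. For a surface in $\PP^{3n-2}$ it relates the $n$-secant $(n-2)$-planes counted by Lehn's formula to the equations of degree $n$ of a secant variety of the adjoint surface (subsection \ref{secants}).
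\item The cohomology of $\DD_L(r)$ tensored with $k$ tautological objects is computed on a degeneracy locus of expected dimension $k$ (theorem \ref{insert}).
\item On every surface with $q=0$ the restriction map is injective for $i=0$ (theorem \ref{regular}).
\item The Main Theorem holds for fine moduli spaces of stable sheaves of any positive rank on rational surfaces with $K_X\cdot H<0$ (theorem \ref{moduli}).
\end{itemize}
Taking Euler characteristics gives a short geometric proof of the known identity (\ref{johnson}). The Main Theorem does not extend as stated to other surfaces (remark \ref{sharp}). For $p_g>0$ we do not determine the cokernel of the restriction map.

The proof goes through tensor products of tautological objects. Let $\G\colon\D^b(X)\to\D^b(X^{[n]})$ be the Fourier--Mukai transform along the universal ideal sheaf, as in \cite{Add} and \cite{KS}. We show that
\begin{equation}\label{introvan}
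\Ho^*\bigl(X^{[n]},\G(E_1)\otimes\dots\otimes\G(E_{2n-1})\otimes(\det\reg_X^{[n]})^{-1}\bigr)=0
\end{equation}
for all $E_i\in\D^b(X)$. The same twist appears in the generating series of \cite{GM}. Eagon--Northcott complexes then enter twice. First, the derived ideal of $Q_V$ is a twist of the symmetric power $S^{2n-1}\G(V)$, so (\ref{introvan}) implies the Main Theorem. Second, the ideal of the diagonal of $X^{[n]}$ is a twist of the same symmetric power of the relative Ext complex. Composition of morphisms links the two and forces (\ref{introvan}). The description of the diagonal as a degeneracy locus is due to Ellingsrud and Str\o mme \cite{ES} and Beauville \cite{Bea}, who used it to compute its cycle class. We use neither Haiman's theorems nor localisation.

\section{Notations and conventions}\label{not}
\begin{enumerate}
\item Varieties are smooth, connected and projective over $\C$. Tensor products, duals, $\sHom$, pull-backs and push-forwards are derived. An object is \textit{acyclic} if all its hypercohomology groups vanish.
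\item The symmetric power $S^cC$ of a complex is the image of the symmetriser on $C^{\otimes c}$, with the usual sign rule. It is a direct summand of $C^{\otimes c}$.
\item An object $C\in\D^b(Y)$ is \textit{two-term} if its fibres have cohomology only in degrees $0$ and $1$. Equivalently, $C$ is represented by a map of vector bundles $C^0\to C^1$.
\item\label{EN} Let $C$ be two-term of rank $-c\le0$. Its \textit{degeneracy scheme} $Q(C)$ is defined by the maximal minors of $C^0\to C^1$. Its points are the $y\in Y$ with $\Ho^0(C_{|y})\ne0$. We set
\[J(C):=S^cC[c]\otimes\det C\,.\]
By lemma \ref{ENlemma} there is an exact triangle
\[J(C)\to\reg_Y\to\reg^\vir_{Q(C)}\]
whose third term is the Eagon--Northcott complex. \textit{Restriction} always means the map induced by the second arrow.
\item We write $\Xi\subset X\times X^{[n]}$ for the universal subscheme, and $\pi$ for any projection which forgets a factor $X$. For $E\in\D^b(X)$ we set $E^{[n]}=\pi_*(E\otimes\reg_\Xi)$ and $\G(E)=\pi_*(E\otimes\I_\Xi)$. There is an exact triangle
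\[\G(E)\to R\Gamma(X,E)\otimes\reg_{X^{[n]}}\to E^{[n]}\,.\]
\item\label{dets} We write $\reg(1)=\det\reg_X^{[n]}$. We use the standard formulas $\omega_{X^{[n]}}\cong\DD_{\omega_X}$ and $\det E^{[n]}\cong\DD_{\det E}(\rk E)$, see \cite{EGL}. Thus
\[\rk\G(E)=\chi(E)-n\rk E\quad,\quad\det\G(E)^{-1}\cong\DD_{\det E}(\rk E)\,.\]
\end{enumerate}

\section{A vanishing criterion}\label{crit}

In this section $Y$ is a variety of dimension $N\ge2$ and $g\colon B\to Y$ is a morphism of varieties. Later $g$ will be the identity or the inclusion of a point. We denote the projections of $W=Y\times B$ by $p_1$ and $p_2$. Let $j=(g,\id)\colon B\to W$ and let $\Gamma=j(B)$ be the graph.

\subsection{Complexes which degenerate along the graph}
\begin{lemma}\label{graph}
Let $\R\in\D^b(W)$ be two-term of rank $1-N$. Assume the following.
\begin{itemize}
\item[(a)] The space $\Ho^0(\R_{|w})$ is zero for $w\notin\Gamma$ and one-dimensional for $w\in\Gamma$.
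\item[(b)] Let $b\in B$ and let $v\colon\Spec\C[\eps]\to Y\times\{b\}$ be a non-zero tangent vector at $j(b)$. Then a generator of $\Ho^0(\R_{|j(b)})$ does not lift to $\Ho^0(v^*\R)$.
\end{itemize}
Then $Q(\R)=\Gamma$ as schemes, and
\[S^{N-1}\R\simeq\I_\Gamma\otimes\det\R^{-1}[1-N]\,.\]
\end{lemma}
\begin{proof}
By (a) the two schemes have the same points. Near $j(b)$ the complex $\R$ is represented by a map $f\colon\reg\to\reg^{\oplus N}$ vanishing at $j(b)$, and $Q(\R)$ is the zero scheme of $f$. The generator in (b) lifts if and only if $v^*f=0$. Hence the differential of $f$ at $j(b)$ has rank $N$. So $Q(\R)$ is smooth and therefore equal to $\Gamma$. Its codimension is the expected one, and lemma \ref{ENlemma} gives $J(\R)\simeq\I_\Gamma$.
\end{proof}

\begin{lemma}\label{ext}
The map $\Ext^1(\reg_\Gamma,\I_\Gamma)\to\Ext^1(\reg_W,\I_\Gamma)$ induced by $\reg_W\to\reg_\Gamma$ is zero.
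\end{lemma}
\begin{proof}
We have $\Ext^1(\reg_\Gamma,\reg_W)=0$ because $\Gamma$ has codimension at least two. Hence $\Hom(\reg_\Gamma,\reg_\Gamma)=\C$ surjects onto $\Ext^1(\reg_\Gamma,\I_\Gamma)$. So the latter is spanned by the class of
\[0\to\I_\Gamma\to\reg_W\to\reg_\Gamma\to0\,.\]
This extension splits after pull-back along $\reg_W\to\reg_\Gamma$.
\end{proof}

\subsection{The criterion}
We fix a complex $\R$ as in lemma \ref{graph} and a morphism $e\colon\reg_B\to j^*\R$. We assume that there is a line bundle $M$ on $Y$ with
\begin{equation}\label{split}
\det\R^{-1}\cong(M\otimes\omega_Y^{-1})\boxtimes g^*M^{-1}\,.
\end{equation}

\begin{defin}
An \textit{action} of $(\R,e)$ on an object $A\in\D^b(Y)$ is a morphism
\[c\colon p_1^*A\otimes\R\to p_2^*g^*A\]
such that $j^*c\circ(\id\otimes e)$ is the identity of $g^*A$.
\end{defin}

\begin{prop}\label{key}
Let $A_1,\dots,A_{N-1}\in\D^b(Y)$ admit actions of $(\R,e)$, and set
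\[T=A_1\otimes\dots\otimes A_{N-1}\otimes M\,.\]
Then the evaluation morphism $R\Gamma(Y,T)\otimes\reg_B\to g^*T$ is zero. If $g=\id_Y$, then $T$ is acyclic.
\end{prop}
\begin{proof}
For $C\in\D^b(W)$ we identify $C\otimes\reg_\Gamma$ with $j_*j^*C$. For $A\in\D^b(Y)$ both $p_1^*A\otimes\reg_\Gamma$ and $p_2^*g^*A\otimes\reg_\Gamma$ are thereby identified with $j_*g^*A$. We call the resulting isomorphism between them $\can_A$.

Set $A=A_1\otimes\dots\otimes A_{N-1}$ and $S=S^{N-1}\R$. Restricting the tensor product of the actions to the summand $S$ of $\R^{\otimes N-1}$ gives a morphism
\[c\colon p_1^*A\otimes S\to p_2^*g^*A\,.\]
The morphism $e^{\otimes N-1}\colon\reg_B\to j^*\R^{\otimes N-1}$ is invariant under permutations, so it factors through $j^*S$. Applying $j_*$ we get $\eta\colon\reg_\Gamma\to S\otimes\reg_\Gamma$. By the definition of an action,
\begin{equation}\label{unit}
(c\otimes\id_{\reg_\Gamma})\circ(\id_{p_1^*A}\otimes\eta)=\can_A\,.
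\end{equation}

Let $\Omega=p_1^*\omega_Y[N]$ be the dualising complex of $p_2$, with trace $\tr\colon p_{2*}\Omega\to\reg_B$. We have $p_{2*}\reg_\Gamma=\reg_B$. So Grothendieck duality provides a morphism $\tau\colon\reg_\Gamma\to\Omega$ with $\tr\circ\,p_{2*}\tau=\id$. Write $M'=p_2^*g^*M$ and consider the composition
\[u\colon p_1^*M\xrightarrow{\res}p_1^*M\otimes\reg_\Gamma\xrightarrow{\can_M}M'\otimes\reg_\Gamma\xrightarrow{\id\otimes\eta}M'\otimes S\otimes\reg_\Gamma\xrightarrow{\id\otimes\tau}M'\otimes S\otimes\Omega\,.\]
By lemma \ref{graph} and (\ref{split}) the target of $u$ is isomorphic to $p_1^*M\otimes\I_\Gamma[1]$. After tensoring with $p_1^*M^{-1}$, the morphism $u$ thus becomes an element of $\Ext^1(\reg_W,\I_\Gamma)$ which factors through $\reg_W\to\reg_\Gamma$. Lemma \ref{ext} gives $u=0$.

Now tensor $u$ with $p_1^*A$ and compose with $c$. The morphisms $c$ and $\tau$ act on different tensor factors, so we may apply $c$ before $\tau$. By (\ref{unit}) the result is the composition
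\begin{equation}\label{zero}
p_1^*T\xrightarrow{\res}p_1^*T\otimes\reg_\Gamma\xrightarrow{\can_T}p_2^*g^*T\otimes\reg_\Gamma\xrightarrow{\id\otimes\tau}p_2^*g^*T\otimes\Omega\,,
\end{equation}
which is therefore zero. Apply $p_{2*}$ to (\ref{zero}). The first two arrows give the evaluation morphism $R\Gamma(Y,T)\otimes\reg_B\to g^*T$. By the projection formula the third arrow gives $\id_{g^*T}\otimes p_{2*}\tau$, which has the left inverse $\id\otimes\tr$. Hence the evaluation morphism is zero.

For $g=\id_Y$ the evaluation morphism corresponds by adjunction to the identity of $R\Gamma(Y,T)$. So $R\Gamma(Y,T)=0$.
\end{proof}

\section{Tensor products of $2n-1$ tautological objects}

In this section $X$ is a surface with $q=0$, and $Y=X^{[n]}$ with $n\ge1$. Thus $N=2n$.

\subsection{The relative Ext complex}\label{relext}
Let $\Xi_1,\Xi_2\subset X\times Y\times Y$ be the two pull-backs of $\Xi$ and set
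\[\R:=\pi_*\sHom(\I_{\Xi_1},\I_{\Xi_2})\in\D^b(Y\times Y)\,.\]
Its formation commutes with base change, and its fibre over $(\xi,\zeta)$ is $R\Hom(\I_\xi,\I_\zeta)$. Let $j$ be the diagonal embedding. The identity of $\I_\Xi$ defines $e\colon\reg_Y\to j^*\R$. For $E\in\D^b(X)$ the cup product followed by evaluation of homomorphisms gives
\begin{equation}\label{action}
c_E\colon p_1^*\G(E)\otimes\R=\pi_*(E\otimes\I_{\Xi_1})\otimes\pi_*\sHom(\I_{\Xi_1},\I_{\Xi_2})\to\pi_*(E\otimes\I_{\Xi_2})=p_2^*\G(E)\,.
\end{equation}
This is compatible with base change, so $j^*c_E\circ(\id\otimes e)=\id$.

\begin{lemma}\label{hilb}
\begin{itemize}
\item[(i)] The rank of $\R$ is $1+p_g-2n$. Its fibres have cohomology only in degrees $0,1,2$, and the map $\Ho^2(\I_\zeta)\to\Ext^2(\I_\xi,\I_\zeta)$ induced by $\I_\xi\subset\reg_X$ is surjective.
\item[(ii)] The complex $\R$ satisfies conditions \textup{(a)} and \textup{(b)} of lemma \ref{graph} for $g=\id_Y$.
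\item[(iii)] We have $\det\R^{-1}\cong(\reg(-1)\otimes\omega_Y^{-1})\boxtimes\reg(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We have $\chi(\I_\xi,\I_\zeta)=\chi(\reg_X)-2n$. The cokernel of the map in question embeds into $\Ext^3(\reg_\xi,\I_\zeta)=0$.

(ii) The space $\Hom(\I_\xi,\reg_X)$ is spanned by the inclusion. So $\Hom(\I_\xi,\I_\zeta)$ is at most one-dimensional, and it is non-zero exactly if $\I_\xi\subset\I_\zeta$, which means $\xi=\zeta$. This is (a).

A tangent vector $v$ at $\zeta$ is an ideal $\I_v\subset\reg_X[\eps]$. A lift of the identity is a homomorphism $\I_v\to\I_\zeta[\eps]$ of flat deformations of $\I_\zeta$, hence an isomorphism. Compose its inverse with the inclusion of $\I_v$. This gives an element of $\Hom(\I_\zeta[\eps],\reg_X[\eps])=\C[\eps]$ which is $1$ modulo $\eps$ and has image $\I_v$. Thus $\I_v=\I_\zeta[\eps]$ and $v=0$. This is (b).

(iii) In the Grothendieck group we have
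\[[\R]=\chi(\reg_X)[\reg]-[p_2^*\reg_X^{[n]}]-[p_1^*\pi_*\sHom(\reg_\Xi,\reg)]+[\pi_*\sHom(\reg_{\Xi_1},\reg_{\Xi_2})]\,.\]
The last complex is supported on the locus where $\xi$ meets $\zeta$. This locus has codimension two, so the determinant of that complex is trivial. Serre duality gives $\pi_*\sHom(\reg_\Xi,\reg)\simeq(\omega_X^{[n]})^\vee[-2]$. Hence $\det\R\cong\det\omega_X^{[n]}\boxtimes\reg(-1)$. Finally, $\det\omega_X^{[n]}\cong\omega_Y\otimes\reg(1)$.
\end{proof}

\subsection{The vanishing}
\begin{prop}\label{van}
Let $p_g=q=0$. For all $E_1,\dots,E_{2n-1}\in\D^b(X)$ the objects
\[\G(E_1)\otimes\dots\otimes\G(E_{2n-1})\otimes\reg(-1)\quad,\quad\G(E_1)^\vee\otimes\dots\otimes\G(E_{2n-1})^\vee\otimes\DD_{\omega_X}(1)\]
are acyclic on $X^{[n]}$.
\end{prop}
\begin{proof}
We have $\Ho^2(\I_\zeta)=\Ho^2(\reg_X)=0$. By lemma \ref{hilb} the complex $\R$ is two-term of rank $1-2n$, it satisfies (a) and (b), and (\ref{split}) holds with $M=\reg(-1)$. By (\ref{action}) each $\G(E_i)$ admits an action. Proposition \ref{key} shows that the first object is acyclic. The second object is its Serre dual.
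\end{proof}

\section{Cohomology of line bundles and degeneracy loci}

In this section we assume $p_g=q=0$.

\subsection{The restriction isomorphism}
\begin{defin}
An object $V\in\D^b(X)$ is \textit{admissible} if $\Ho^i(V\otimes\I_\xi)=0$ for all $i\ne0,1$ and all $\xi\in X^{[n]}$, that is, if $\G(V)$ is two-term. If moreover $\rk\G(V)\le0$, we set $Q_V:=Q(\G(V))$.
\end{defin}
A vector bundle $V$ is admissible if and only if $\Ho^2(V)=0$. So the following contains the Main Theorem.

\begin{theorem}\label{sv}
Let $V\in\D^b(X)$ be admissible with $\rk V=r+1$, $\det V=L$ and $\chi(V)=(r-1)n+1$. Then restriction is an isomorphism
\[\Ho^*\bigl(X^{[n]},\DD_L(r)\bigr)\xrightarrow{\cong}\Ho^*\bigl(X^{[n]},\DD_L(r)\otimes\reg_{Q_V}^\vir\bigr)\,.\]
\end{theorem}
\begin{proof}
By section \ref{not} (\ref{dets}) the complex $\G(V)$ has rank $1-2n$, and $\det\G(V)\otimes\DD_L(r)\cong\reg(-1)$. Tensoring the triangle of section \ref{not} (\ref{EN}) with $\DD_L(r)$ gives the triangle
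\begin{equation}\label{triangle}
S^{2n-1}\G(V)[2n-1]\otimes\reg(-1)\to\DD_L(r)\to\DD_L(r)\otimes\reg^\vir_{Q_V}\,.
\end{equation}
Up to shift, its first term is a direct summand of $\G(V)^{\otimes2n-1}\otimes\reg(-1)$. This is acyclic by proposition \ref{van}.
\end{proof}

\begin{remark}
The theorem applies to every line bundle $\DD_L(r)$. Indeed, $\reg_X$ and $\omega_X[1]$ are admissible. So is any line bundle $A$ on a smooth curve $C\subset X$. So is $A'[-1]$, where $A'$ is a line bundle of degree at least $2g(C')-1+n$ on a smooth curve $C'\subset X$. Now take
\[V=\reg_X^{\oplus a}\oplus\omega_X[1]^{\oplus b}\oplus A\oplus A'[-1]\]
with $a-b=r+1$ and $\reg_X(C-C')\cong L\otimes\omega_X^{\otimes b}$. The degree of $A$ can be chosen so that $\chi(V)$ has any prescribed value.
\end{remark}

\subsection{Consequences}
\begin{cor}\label{conseq}
Let $V$ be as in theorem \ref{sv}.
\begin{itemize}
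\item[(i)] We have $\Ho^i(\DD_L(r))=0$ for $i>\dim Q_V$. If $\DD_L(r)$ is not acyclic, then $Q_V\neq\emptyset$.
\item[(ii)] Let $Q^0\subset Q_V$ be the open subscheme of isolated points. Then the restriction map $\Ho^0(X^{[n]},\DD_L(r))\to\Ho^0(Q^0,\DD_L(r))$ is surjective. Hence $\length Q^0\le h^0(\DD_L(r))$.
\item[(iii)] If $Q_V$ is finite, then $\DD_L(r)$ has no higher cohomology and
\[\Ho^0(X^{[n]},\DD_L(r))\cong\Ho^0(Q_V,\DD_L(r))\,.\]
\end{itemize}
\end{cor}
\begin{proof}
The cohomology sheaves of $\reg^\vir_{Q_V}$ lie in degrees $\le0$ and are supported on $Q_V$. This gives (i). It also shows that $\reg^\vir_{Q_V}$ is a direct sum of complexes supported on the connected components of $Q_V$. By lemma \ref{ENlemma} the part supported on $Q^0$ is $\reg_{Q^0}$. This gives (ii) and (iii).
\end{proof}

We also recover the numerical statement proved in \cite{GM}.

\begin{cor}\label{numerical}
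The identity \textup{(\ref{johnson})} holds for every $V\in\D^b(X)$ which satisfies \textup{(\ref{num})}.
\end{cor}
\begin{proof}
The first term of (\ref{triangle}) is defined and acyclic whether or not $V$ is admissible. Apply lemma \ref{porteous} to $C=\G(V)$ and note that $c(-[\G(V)])=c(V^{[n]})$.
\end{proof}

\subsection{Secant planes and equations of secant varieties}\label{secants}
Let $U\in\D^b(X)$ be admissible with $\rk U=r-1$ and $\chi(U)=(r+1)n-1$. Then $\G(U)^\vee[-1]$ is two-term of rank $1-2n$. We denote its degeneracy scheme by $Q^U$. Its points are the $\xi$ with $\Ho^1(U\otimes\I_\xi)\ne0$, and its virtual length is the Segre number $\int s_{2n}(U^{[n]})$.

\begin{theorem}\label{segre}
Let $U$ be as above and $L=\omega_X\otimes\det U$. Then restriction is an isomorphism
\[\Ho^*\bigl(X^{[n]},\DD_L(r)\bigr)\xrightarrow{\cong}\Ho^*\bigl(X^{[n]},\DD_L(r)\otimes\reg_{Q^U}^\vir\bigr)\,,\]
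and corollary \ref{conseq} holds with $Q^U$ in place of $Q_V$.
\end{theorem}
\begin{proof}
Set $C=\G(U)^\vee[-1]$. Then $\det C\cong\det\G(U)$, so $\det C\otimes\DD_L(r)\cong\DD_{\omega_X}(1)$. Hence, up to shift, $J(C)\otimes\DD_L(r)$ is a direct summand of $(\G(U)^\vee)^{\otimes2n-1}\otimes\DD_{\omega_X}(1)$. This is acyclic by proposition \ref{van}. The proof of corollary \ref{conseq} applies without change.
\end{proof}

Now let $n\ge2$ and let $H$ be a line bundle with $h^0(H)=3n-1$ and $h^1(H)=h^2(H)=0$. Then $Q^H$ parametrises the subschemes of length $n$ which impose dependent conditions on $|H|$. If $H$ is very ample, these are the subschemes of $X\subset\PP^{3n-2}$ which lie on an $(n-2)$-plane.

Set $L=\omega_X\otimes H$. Let $\Sigma\subset\Ho^0(L)^\vee$ be the set of linear combinations of $n-1$ evaluation functionals at points of $X$. Its closure is the cone over the $(n-1)$-secant variety of the adjoint image of $X$. Let $I(\Sigma)_n\subset S^n\Ho^0(L)$ be the space of forms of degree $n$ which vanish on $\Sigma$.

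\begin{cor}\label{seccor}
The total length of the isolated points of $Q^H$ is at most $\dim I(\Sigma)_n$. If $Q^H$ is finite, restriction gives an isomorphism $I(\Sigma)_n\cong\Ho^0(Q^H,\DD_L(2))$. In that case
\[\dim I(\Sigma)_n=\int_{X^{[n]}}s_{2n}(H^{[n]})\,.\]
\end{cor}
\begin{proof}
By theorem \ref{segre} it suffices to show that $\Ho^0(\DD_L(2))=I(\Sigma)_n$. We have $\Ho^0(\DD_L)=S^n\Ho^0(L)$. The discriminant identifies $\reg(2)$ with the ideal of the reduced divisor of non-reduced subschemes, see \cite{Leh}. So $\Ho^0(\DD_L(2))$ consists of the forms $f$ whose polarisation $\tilde f$ satisfies $\tilde f(x_1,x_1,x_2,\dots,x_{n-1})=0$ for all evaluation functionals $x_i$.

Expand $f(t_1x_1+\dots+t_{n-1}x_{n-1})$ as a polynomial in the $t_i$. Each coefficient is a positive multiple of a value of $\tilde f$ with a repeated argument. The coefficient of $t_1^2t_2\cdots t_{n-1}$ is a positive multiple of $\tilde f(x_1,x_1,x_2,\dots,x_{n-1})$. Hence the condition says that $f$ vanishes on $\Sigma$.
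\end{proof}

\begin{example}
Let $X$ be the blow-up of $\PP^2$ in $13$ general points, let $H$ be given by the quintics through these points, and let $n=3$. Every triple of points on an exceptional curve is dependent, so $Q^H$ contains $13$ copies of $\PP^3$. The formula for $s_6(H^{[3]})$ in \cite{Leh} gives the value $-12$, which says nothing about the number of isolated points.

The adjoint image is the Veronese surface, and its secant variety is a cubic hypersurface. By corollary \ref{seccor} the scheme $Q^H$ therefore has at most one isolated point. This bound is attained. The pencil of quartics through the $13$ points has three further base points, and these are dependent by the Cayley--Bacharach theorem. For a nearby dependent triple, the Serre construction on the $16$ points gives a small deformation of the rigid bundle $\reg_{\PP^2}(4)^{\oplus2}$. So the $16$ points are again cut out by two quartics, and the triple is the same.
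\end{example}

\section{Generalisations}

\subsection{Tensor products of tautological objects}
\begin{theorem}\label{insert}
Let $p_g=q=0$ and $0\le k\le2n-1$. Let $V$ be admissible with $\rk V=r+1$, $\det V=L$ and $\chi(V)=(r-1)n+1+k$, so that $Q_V$ has expected dimension $k$. For $E_1,\dots,E_k\in\D^b(X)$ set
\[P=\G(E_1)\otimes\dots\otimes\G(E_k)\otimes\DD_L(r)\,.\]
Then restriction is an isomorphism $\Ho^*(X^{[n]},P)\cong\Ho^*(X^{[n]},P\otimes\reg^\vir_{Q_V})$.
\end{theorem}
\begin{proof}
The rank of $\G(V)$ is $-(2n-1-k)$. Up to shift, $J(\G(V))\otimes P$ is thus a direct summand of
\[\G(V)^{\otimes2n-1-k}\otimes\G(E_1)\otimes\dots\otimes\G(E_k)\otimes\reg(-1)\,.\]
Apply proposition \ref{van}.
\end{proof}

\begin{remark}
If the $E_i$ are acyclic, then $P[k]\simeq E_1^{[n]}\otimes\dots\otimes E_k^{[n]}\otimes\DD_L(r)$. For arbitrary $E_i$ this tensor product is a successive extension of the objects
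\[\bigotimes_{i\notin I}R\Gamma(X,E_i)\otimes\bigotimes_{i\in I}\G(E_i)[1]\otimes\DD_L(r)\quad,\quad I\subset\{1,\dots,k\}\,.\]
The theorem applies to each of them, with a locus of expected dimension $|I|$.
\end{remark}

\subsection{Surfaces with $p_g>0$}
Here $\R$ is no longer two-term. We remove the contribution of $\Ho^2(\reg_X)$ by choosing a splitting, a device also used by Gholampour and Thomas \cite{GT}. We make this choice for one point of the second factor at a time. For this reason we only get a statement about global sections.

\begin{theorem}\label{regular}
Let $X$ be any surface with $q=0$. Let $V$ be a vector bundle satisfying \textup{(\ref{num})} and $\Ho^2(V)=0$. Then restriction
\[\Ho^0\bigl(X^{[n]},\DD_L(r)\bigr)\to\Ho^0\bigl(X^{[n]},\DD_L(r)\otimes\reg^\vir_{Q_V}\bigr)\]
is injective. If $Q_V$ is finite, then $h^0(\DD_L(r))\le\int_{X^{[n]}}c_{2n}(V^{[n]})$.
\end{theorem}
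\begin{proof}
Fix $\zeta\in Y=X^{[n]}$, and let $g$ be the inclusion of $B=\{\zeta\}$. Let $\R_\zeta$ be the restriction to $Y\times\{\zeta\}$ of the complex of subsection \ref{relext}. Set $K=\Ho^2(\I_\zeta)[-2]$ and choose a morphism $K\to R\Gamma(X,\I_\zeta)$ which is the identity on $\Ho^2$. Define $\R'$ as the cone of the composition
\[K\otimes\reg_Y\to R\Gamma(X,\I_\zeta)\otimes\reg_Y\to\R_\zeta\,,\]
where the second arrow is induced by $\I_\Xi\subset\reg$. Let $e'$ be the image of $e$ in $\R'_{|\zeta}$.

By lemma \ref{hilb} (i) the complex $\R'$ is two-term of rank $1-2n$. The morphism $\R_\zeta\to\R'$ induces an isomorphism on $\Ho^0$ after pull-back to a point or to $\Spec\C[\eps]$. So $\R'$ satisfies (a) and (b). Since $\det\R'\cong\det\R_\zeta$, condition (\ref{split}) holds with $M=\reg(-1)$.

Next we show that $\G(V)$ admits an action of $(\R',e')$. Consider the morphism
\[c_V\colon\G(V)\otimes\R_\zeta\to R\Gamma(X,V\otimes\I_\zeta)\otimes\reg_Y\]
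given by (\ref{action}). By associativity of composition, its restriction to $\G(V)\otimes K$ factors through the pull-back to $Y$ of the cup product
\[R\Gamma(X,V)\otimes K\to R\Gamma(X,V\otimes\I_\zeta)\,.\]
This is a morphism of complexes of vector spaces. Its source has cohomology in degrees $\ge2$ and its target in degrees $\le1$, so it is zero. Hence $c_V$ factors through $\G(V)\otimes\R'$, and any such factorisation is an action.

By proposition \ref{key}, evaluation at $\zeta$ is zero on the cohomology of $\G(V)^{\otimes2n-1}\otimes\reg(-1)$. It is then also zero on the cohomology of the first term of the triangle (\ref{triangle}). A section in the kernel of restriction comes from that term, so it vanishes at $\zeta$. Since $\zeta$ was arbitrary, the section is zero. The inequality follows from lemmas \ref{ENlemma} and \ref{porteous}.
\end{proof}

\begin{remark}\label{sharp}
The hypotheses on $X$ are needed already for $n=1$. Let $V$ be a vector bundle of rank $r+1\ge2$ with $h^0(V)=r$ and no higher cohomology, and let $Q_V\subset X$ be finite. The exact sequence
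\[0\to\reg_X^{\oplus r}\to V\to\I_{Q_V}\otimes L\to0\]
gives $\Ho^i(\I_{Q_V}\otimes L)\cong\Ho^{i+1}(\reg_X)^{\oplus r}$ for $i\ge0$. So restriction is injective on sections if and only if $q=0$. It is bijective in all degrees if and only if $p_g=q=0$.
\end{remark}

\subsection{Other moduli spaces}
A numerical correspondence in higher rank was conjectured by G\"ottsche and Kool \cite{GK}. It was proved for K3 surfaces by Oberdieck \cite{Obe}, and Marian \cite{Mar} proved a version for curves. Our cohomological statement extends as follows.

Let $X$ and $Y$ be varieties with $N=\dim Y\ge2$. Let $\F\in\D^b(X\times Y)$ be a family with members $F_y\in\D^b(X)$. Define $\G$ and $\R$ as before, with $\F$ in place of $\I_\Xi$. We make the following assumptions.
\begin{itemize}
\item[(M1)] We have $\Ext^i(F_y,F_z)=0$ for $i\ne0,1$ and all $y,z\in Y$.
\item[(M2)] We have $\Hom(F_y,F_z)=0$ for $y\ne z$, and $\Hom(F_y,F_y)=\C$.
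\item[(M3)] The Kodaira--Spencer maps $T_yY\to\Ext^1(F_y,F_y)$ are bijective.
\item[(M4)] The line bundle $\det\R$ is an exterior product of line bundles on $Y$.
\end{itemize}
Fix a member $F$ of the family. For $v\in\K(X)$ let $\Theta_v=\det\G(v)^{-1}$ be the associated determinant line bundle.

\begin{theorem}\label{moduli}
Assume \textup{(M1)--(M4)}. Let $v\in\K(X)$ satisfy $\chi(v\otimes F)=0$, and let $V\in\D^b(X)$ have class $v+[F^\vee]$. Then
\[\chi(Y,\Theta_v)=\int_Yc_N(-[\G(V)])\,.\]
If $\G(V)$ is two-term, restriction is an isomorphism $\Ho^*(Y,\Theta_v)\cong\Ho^*(Y,\Theta_v\otimes\reg^\vir_{Q(\G(V))})$.
\end{theorem}
\begin{proof}
By (M1)--(M3) the complex $\R$ is two-term of rank $1-N$ and satisfies (a). A lift of the identity as in (b) trivialises the corresponding first order deformation, so (b) follows from (M3).

Write $\det\R^{-1}\cong L_1\boxtimes L_2$. Restricting to the slice $\{F\}\times Y$ gives $L_2\cong M^{-1}$ with $M=\det\G(F^\vee)$. The restriction of $\R$ to the diagonal has the cohomology sheaves $\reg_Y$ and $T_Y$, so $L_1\otimes L_2\cong\omega_Y^{-1}$. Thus (\ref{split}) holds. The morphism (\ref{action}) is again an action. By proposition \ref{key} the object $\G(V)^{\otimes N-1}\otimes M$ is acyclic.

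Now $\rk\G(V)=\chi(F,F)=1-N$ and $\det\G(V)\otimes\Theta_v\cong M$. Hence
\[S^{N-1}\G(V)\otimes\det\G(V)\otimes\Theta_v\]
is acyclic. The two assertions follow from lemmas \ref{porteous} and \ref{ENlemma}.
\end{proof}

\begin{example}
Let $X$ be a rational surface and $H$ a polarisation with $K_X\cdot H<0$. Let $Y$ be a connected component, of dimension at least two, of a fine projective moduli space of Gieseker stable sheaves of positive rank. Stability gives (M2). It also gives $\Ext^2(F_y,F_z)\cong\Hom(F_z,F_y\otimes\omega_X)^\vee=0$. Hence $Y$ is smooth and (M1) and (M3) hold. Since $X$ has a full exceptional collection, $\K(X\times Y)=\K(X)\otimes\K(Y)$. So $[\R]$ is a sum of exterior products, and (M4) follows.
\end{example}

\appendix
\section{Eagon--Northcott complexes}

Let $Y$ be a variety. Let $C=[A\xrightarrow{\varphi}A']$ be a complex of vector bundles on $Y$ in degrees $0$ and $1$, of ranks $a$ and $a+c$ with $c\ge0$. After adding a trivial summand to both terms we may assume $a\ge1$. Let $\rho\colon\PP(A)\to Y$ be the bundle of lines in $A$. The map $\varphi$ induces a section of $\rho^*A'\otimes\reg_{\PP(A)}(1)$, and we denote its Koszul complex by $\mathcal K$. We define $\reg^\vir_{Q(C)}$ as the Eagon--Northcott complex of $\varphi^\vee$. Its terms are $\reg_Y$ in degree $0$ and
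\[(S^iA^\vee)^\vee\otimes\det A\otimes\wedge^{a+i}A'^\vee\]
in degree $-i-1$ for $0\le i\le c$. The last differential is given by the maximal minors and the others by contraction with $\varphi$.

\begin{lemma}\label{ENlemma}
\begin{itemize}
\item[(i)] We have $\reg^\vir_{Q(C)}\simeq\rho_*\mathcal K$. This complex is exact outside $Q(C)$. It is a resolution of $\reg_{Q(C)}$ on every open set on which $Q(C)$ has codimension $c+1$.
\item[(ii)] There is an exact triangle $S^cC[c]\otimes\det C\to\reg_Y\to\reg^\vir_{Q(C)}$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is classical, see \cite[Appendix B.2]{Laz} and \cite[Theorem A2.10]{Eis}.

For (ii), the term of $S^cC[c]$ in degree $-i$ is $S^iA\otimes\wedge^{c-i}A'$. Up to sign its differential is
\[x_1\cdots x_i\otimes\beta\mapsto\sum_tx_1\cdots\hat x_t\cdots x_i\otimes\varphi(x_t)\wedge\beta\,.\]
The isomorphism $\wedge^{c-i}A'\otimes\det A'^\vee\cong\wedge^{a+i}A'^\vee$ turns the wedge product into contraction. In characteristic zero we have $S^iA\cong(S^iA^\vee)^\vee$, and this turns differentiation into the transpose of multiplication. Hence $S^cC[c]\otimes\det C$ is the part of the Eagon--Northcott complex in negative degrees, shifted by $[-1]$.
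\end{proof}

\begin{lemma}\label{porteous}
Let $N=\dim Y\ge1$ and let $C\in\D^b(Y)$ be any object of rank $1-N$. Then for every line bundle $\Theta$ on $Y$ we have
\[\chi(\Theta)-\chi\bigl(S^{N-1}C[N-1]\otimes\det C\otimes\Theta\bigr)=\int_Yc_N(-[C])\,.\]
\end{lemma}
\begin{proof}
Represent $C$ by a bounded complex of vector bundles and separate its even and odd terms. This shows $[S^cC[c]]=\lambda^c(-[C])$ in $\K(Y)$. So both sides depend only on $[C]$, and we may assume $C=[A\to A']$ as above with $c=N-1$. By lemma \ref{ENlemma} the left-hand side equals $\chi(\PP(A),\mathcal K\otimes\rho^*\Theta)$. The rank of $A'$ equals $\dim\PP(A)$. By Riemann--Roch this Euler characteristic is therefore the degree of the top Chern class of $\rho^*A'\otimes\reg_{\PP(A)}(1)$. The push-forward of that class to $Y$ is $c_N([A']-[A])$.
\end{proof}

\end{document}
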